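# Mapping class groups have infinite Burnside quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be an orientable surface of finite type with infinite mapping class group. We prove that, for all sufficiently divisible $n$, the subgroup of $\mathrm{Mod}(S)$ generated by all $n$-th powers has infinite index. This answers a question of N. V. Ivanov. More precisely, every subgroup of $\mathrm{Mod}(S)$ that is not virtually abelian has infinite image in some quotient of finite exponent.

## 1. Introduction

For a group $G$, let $G^n$ be the subgroup generated by all $n$-th powers. Let $S$ be a connected closed orientable surface with finitely many points removed. In his list of problems on mapping class groups, Ivanov [Iva2] asked whether $\mathrm{Mod}(S)^n$ has infinite index in $\mathrm{Mod}(S)$ for large $n$. A divisibility condition on $n$ is necessary: for the closed surface $S_g$ of genus $g\ge3$, Funar [Fun] showed that the quotient is trivial unless $4g+2$ divides $n$.

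**Theorem A.** *Let $J\le \mathrm{Mod}(S)$ be a subgroup that is not virtually abelian. There is $n_0$ such that, for every positive multiple $n$ of $n_0$, the image of $J$ in $\mathrm{Mod}(S)/\mathrm{Mod}(S)^n$ is infinite. In particular, $\mathrm{Mod}(S_g)$ has an infinite quotient of finite exponent for every $g\geq 1$.*

The hypothesis on $J$ is necessary, since abelian subgroups of $\mathrm{Mod}(S)$ are finitely generated. For $g\ge2$, the theorem applies for instance to the Torelli group, to every term of the Johnson filtration, and to the handlebody group.

Let $\mathrm{Mod}(S)[p]$ be the kernel of the action on $H_1(S;\mathbb F_p)$. In this subgroup the exponent can be a prime power.

**Theorem B.** *Let $J$ be as above and let $p$ be an odd prime. For all large $k$, the image of $J\cap \mathrm{Mod}(S)[p]$ in $\mathrm{Mod}(S)[p]/\mathrm{Mod}(S)[p]^{p^k}$ is infinite.*

By Zelmanov's theorem [Zel], the quotient in Theorem B has a smallest subgroup of finite index. That subgroup is infinite, is finitely generated, and has no nontrivial finite quotient. This gives the following.

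**Corollary C.** *If $\mathrm{Mod}(S)$ is infinite and $p$ is an odd prime, then a finite index subgroup of $\mathrm{Mod}(S)$ maps onto an infinite simple group whose exponent is a power of $p$.*

### Previous results

Ivanov's question had a positive answer in genus one (Newman, see [Fun]) and in genus two (Funar [Fun]). In those cases a finite index subgroup maps onto a nonabelian free group. For closed surfaces of genus at least three, to my knowledge, no infinite quotient of finite exponent was known. The closest results are these.

* Coulon [Cou1, Cou2] constructed quotients in which each pseudo-Anosov element either has order dividing $n$ or is identified with a periodic or reducible element. All reducible subgroups embed in these quotients, so they are not torsion groups.
* Quotients by suitable powers of all Dehn twists are acylindrically hyperbolic [DHS] and hierarchically hyperbolic [BHMS]. The same holds for random quotients [ABMNR].
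* Behrstock, Hagen, Martin and Sisto [BHMS] constructed non-elementary hyperbolic quotients, assuming that all hyperbolic groups are residually finite. With [IO], this would answer Ivanov's question. Recent preprints give counterexamples to that assumption [OAI, ST].

### Method

We follow the bottom-up strategy of [BHMS], using spinning families [CMM] and the bending arguments of [DHS, CM, ABMNR]. We treat one orbit of subsurfaces at a time, starting with annuli. Where [BHMS] makes the group supported on a subsurface finite, we make it a group of finite exponent, usually infinite. Three things are needed for this.

1. A class of actions, called *tame*, that survives such fillings without any properness assumption (Sections 2, 3 and 6).
2. A Burnside theorem for tame actions that controls the almost fixed points of elliptic elements in the limit group (Section 4). Its induction follows the scheme of Delzant–Gromov [DG] and Coulon, with spinning families in place of hyperbolic cones.
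3. A correction of annular projections (Section 7). A long product of twists about curves disjoint from a curve $c$ can twist arbitrarily far around $c$, so these projections do not descend to the quotients. Related extension problems are studied in [FMS, Tao].

**Conventions.** Graphs are connected, and distances are measured between vertices. A graph is $\delta$-hyperbolic, with $\delta\ge1$, if geodesic triangles are $\delta$-slim. We write $\tau(g)$ for stable translation length, and $\mathrm{St}_r(x,y)$ for the set of group elements moving both $x$ and $y$ by at most $r$. An action is *acylindrical* if, for each $r$, the size of $\mathrm{St}_r(x,y)$ is uniformly bounded once $d(x,y)$ is large enough. Bars denote images in a quotient.

## 2. Spinning families and folds

**Definition 2.1.** Let $\theta\geq1$. A *$\theta$-system* consists of a group $G$, a $G$-set $\Omega$, an invariant subset $\mathcal Y\subset\Omega$, and the following equivariant data. For each $Y\in\mathcal Y$ there is a nonempty set $\Omega_Y$ with $\mathcal Y\setminus\{Y\}\subset\Omega_Y\subset\Omega\setminus\{Y\}$, and a pseudometric $d_Y$ on $\Omega_Y$. Elements of $\Omega_Y$ are said to *cut* $Y$. An inequality $d_Y(x,y)>c$ includes the assertion that $x$ and $y$ cut $Y$. We require:

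* **(S1)** If $Y,Z\in\mathcal Y$ and $d_Y(x,Z)>\theta$, then $x$ cuts $Z$ and $d_Z(x,Y)\le\theta$.
* **(S2)** For $x,y\in\Omega$, only finitely many $Y$ satisfy $d_Y(x,y)>\theta$.

An *$L$-spinning family* is a family of subgroups $N_Y\le G$ such that $gN_Yg^{-1}=N_{gY}$, the group $N_Y$ fixes every element that does not cut $Y$, and $d_Y(x,hx)\ge L$ for all $x\in\Omega_Y$ and $h\in N_Y\setminus\{1\}$.

In Sections 2 and 3 we fix such a family, together with a number $\lambda$ satisfying
$$\lambda\ge100\theta,\qquad L\ge100\lambda .$$
Put $N=\langle N_Y:Y\in\mathcal Y\rangle$. For $x\in\Omega$ put $N_x=\langle N_Y: x\text{ does not cut }Y\rangle$.

A pair $(x,y)$ is *$c$-folded at $Y$* if both elements cut $Y$ and $d_Y(x,hy)\le c$ for some $h\in N_Y\setminus\{1\}$. This is symmetric in $x$ and $y$, and it implies $d_Y(x,y)\ge L-c$. A pair is *$c$-reduced* if it is not $c$-folded at any $Y$. *Reduced* means $70\theta$-reduced.

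We use two standard consequences of (S1) and the triangle inequality [BBF].

* *Order.* The finite set $\{Y:d_Y(x,y)>3\theta\}$ is totally ordered by declaring $Y<Z$ if $d_Y(x,Z)>\theta$. If $Y<Z$, then $d_Z(x,Y)\le\theta$ and $d_Y(Z,y)\le\theta$.
* *Chains.* A sequence $(Y_i)$ is a *chain* if $d_{Y_i}(Y_{i-1},Y_{i+1})>2\theta$ for all $i$. Its terms are distinct. For $j<i<k$ we have $d_{Y_i}(Y_j,Y_{i-1})\le\theta$ and $d_{Y_i}(Y_{i+1},Y_k)\le\theta$.

### A length function

A *marking* is a finite list of elements of $\Omega$ such that every $Y$ is cut by some entry. We evaluate $d_Y$ on a marking by using its first entry that cuts $Y$. Every list extends to a marking.

Markings satisfy (S2). They also satisfy (S1). Indeed, suppose that $x_i$ is the entry used at $Y$ and that $d_Y(x_i,Z)>\theta$. The entry used at $Z$ is either $x_i$, or an earlier entry, which does not cut $Y$. In both cases (S1) puts it within $\theta$ of $Y$ in $d_Z$.

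Let $\mathcal V$ be the disjoint union of $\mathcal Y$ and the set of markings. Setting $d_\mu\equiv0$ for markings $\mu$, the set $\mathcal V$ satisfies the projection axioms. We use the following results of Bestvina, Bromberg, Fujiwara and Sisto [BBFS, Theorem 4.1 and Sections 2–3].

* **(B1)** There are symmetric, $G$-equivariant functions $e_Y$ on pairs in $\mathcal V\setminus\{Y\}$ that satisfy the triangle inequality and $|e_Y-d_Y|\le2\theta$. Write $a\equiv_Yb$ if $e_Y(a,\cdot)=e_Y(b,\cdot)$. If $e_Y(a,Z)>11\theta$, then $a\equiv_ZY$.
* **(B2)** The set $I(a,b)=\{Y:e_Y(a,b)>33\theta\}$ is finite and totally ordered. If $Y<Z$, then $a\equiv_ZY$ and $b\equiv_YZ$. For $Z\in I(a,b)$, the elements before $Z$ form $I(a,Z)$, and those after $Z$ form $I(Z,b)$.
* **(B3)** Let $\mathcal Y\subset\mathcal V'\subset\mathcal V$. The *projection complex* has vertex set $\mathcal V'$, with $a,b$ adjacent if $I(a,b)=\emptyset$. It is hyperbolic, and the *standard paths* $a,I(a,b),b$ are quasigeodesics, all with absolute constants. If a geodesic from $a$ to $b$ avoids $Y$, then $d_Y(a,b)\le222\theta$ (see also [ABMNR, Section 2.3]).

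Put $\Theta=2\lambda$ and
$$f(t)=\min\{\max\{t-\Theta,0\},10\Theta\},\qquad \ell(a,b)=\sum_{Y\in I(a,b)}f(e_Y(a,b)).$$

**Lemma 2.2.** *Let $a,b,c\in\mathcal V$.*

1. *If $Z\in I(a,b)$, then $\ell(a,b)=\ell(a,Z)+\ell(Z,b)+f(e_Z(a,b))$.*
2. *We have $\ell(a,b)\le\ell(a,c)+\ell(c,b)+f(e_c(a,b))+2\Theta$, where the $f$-term is omitted unless $c\in I(a,b)$.*
3. *If $h\in N_Y\setminus\{1\}$ and $d_Y(a,hb)\le\lambda$, then $\ell(a,hb)\le\ell(a,b)-8\Theta$.*

*Proof.* Part (1) follows from (B2).

For (2), take $Y<Z<W$ in $I(a,b)\setminus\{c\}$. Since $e_Z(Y,W)>33\theta$, one of $e_Z(c,Y)$ and $e_Z(c,W)$ exceeds $11\theta$. So $c\equiv_YZ\equiv_Yb$ or $c\equiv_WZ\equiv_Wa$. Hence, with at most two exceptions, each term of $\ell(a,b)$ not indexed by $c$ is a term of $\ell(a,c)$ or of $\ell(c,b)$. For the exceptions, use $f(s+t)\le f(s)+f(t)+\Theta$.

For (3), part (1) gives $\ell(a,b)=\ell(a,Y)+\ell(Y,b)+10\Theta$. Part (2) and $hY=Y$ give $\ell(a,hb)\le\ell(a,Y)+\ell(Y,b)+2\Theta$. ∎

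For $x,y\in\Omega$, let $F(x,y)$ be the integer part of the infimum of $\ell(\mu,\nu)$, over markings $\mu,\nu$ with first entries $x,y$. This function is $G$-invariant. By Lemma 2.2(3), if $h\in N_Y\setminus\{1\}$ and $d_Y(x,hy)\le\lambda$, then $F(x,hy)<F(x,y)$. So finitely many such moves $y\mapsto hy$ make any pair $\lambda$-reduced.

### A Greendlinger lemma

The shortening lemma of [CM] produces a large projection. We need a stronger form, in which one rotation removes the whole projection.

**Theorem 2.3.** *If $x\in\Omega$ and $\sigma\in N\setminus N_x$, then $(x,\sigma x)$ is $40\theta$-folded at some $Y$. In particular, $\mathrm{Stab}_N(x)=N_x$.*

*Proof.* Fix a marking $o$ with first entry $x$. The group $N_Y$ acts freely on the $\equiv_Y$-classes. Choose a set $D_Y\subset\mathcal V\setminus\{Y\}$ that consists of one class from each orbit and contains every $a$ with $e_Y(o,a)\le L/3$. This is possible because $2L/3<L-2\theta$. Call $Y$ *standard* if $Y\in D_Z$ for all $Z\ne Y$.

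*Step 1: the groups $N_Y$ with $Y$ standard generate $N$.* It suffices to move any $Y$ to a standard element using these groups. Call $Z\neq Y$ *bad* for $Y$ if $Y\notin D_Z$. A bad $Z$ has $e_Z(o,Y)>L/3$, so it lies in $I(o,Y)$ and contributes $10\Theta$ to $\ell(o,Y)$.

Let $Z$ be the first bad element. It is standard: if $Z\notin D_W$, then $W\in I(o,Z)$ and $Y\equiv_WZ$, so $W$ is an earlier bad element. Choose $h\in N_Z$ with $hY\in D_Z$.

If $e_Z(o,hY)\le\Theta$, then Lemma 2.2(1),(2) give $\ell(o,hY)\le\ell(o,Y)-8\Theta$. Otherwise
$$I(o,hY)=I(o,Z)\cup\{Z\}\cup hI(Z,Y)\qquad\text{and}\qquad \ell(o,hY)\le\ell(o,Y).$$
In this case all bad elements for $hY$ lie in $hI(Z,Y)$, so the number of elements from the first bad one onwards decreases. Thus the process terminates.

*Step 2: $(o,\sigma o)$ is $40\theta$-folded for every $\sigma\in N\setminus\{1\}$.* Write $\sigma=h_1\cdots h_k$, where $h_i\in N_{Y_i}\setminus\{1\}$, each $Y_i$ is standard, and $Y_i\ne Y_{i+1}$. Put $Y_0=Y_{k+1}=o$ and $o_i=h_{i+1}\cdots h_ko$. We show by descending induction that
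$$o_i\in D_{Y_i}\qquad\text{and}\qquad e_{Y_i}(o_i,Y_{i+1})\le11\theta .$$
This is clear for $i=k$. If it holds for $i+1$, then $o_i=h_{i+1}o_{i+1}\notin D_{Y_{i+1}}$, whereas $Y_i\in D_{Y_{i+1}}$. So (B1) gives the inequality. Also $e_{Y_{i+1}}(o,o_i)>L/3$, so one of $e_{Y_{i+1}}(o_i,Y_i)$ and $e_{Y_{i+1}}(o,Y_i)$ exceeds $11\theta$. In the first case $o_i\equiv_{Y_i}Y_{i+1}\in D_{Y_i}$. In the second case $o\equiv_{Y_i}Y_{i+1}$, so $e_{Y_i}(o,o_i)\le11\theta$ and again $o_i\in D_{Y_i}$.

The same argument for $\sigma^{-1}$ gives $e_{Y_i}(w_i^{-1}o,Y_{i-1})\le11\theta$, where $w_i=h_1\cdots h_{i-1}$.

Some $i$ satisfies $e_{Y_i}(Y_{i-1},Y_{i+1})\le11\theta$. Otherwise (B1) gives inductively $o\equiv_{Y_i}Y_{i-1}$, and finally $e_{Y_k}(o,o)>11\theta$, which is false. For such an $i$ we have $d_{Y_i}(w_i^{-1}o,o_i)\le35\theta$. Translating by $w_i$ gives $d_Y(o,h\sigma o)\le35\theta$, with $Y=w_iY_i$ and $h=w_ih_i^{-1}w_i^{-1}$.

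*Step 3.* Choose $\sigma'\in N_x\sigma N_x$ minimizing the integer part of $\ell(o,\sigma'o)$. Then $\sigma'\ne1$, so Step 2 gives $Y$ and $h$ for $\sigma'$. If $x$ or $\sigma'x$ did not cut $Y$, then $h\sigma'$ would lie in $N_x\sigma N_x$, and Lemma 2.2(3) would contradict minimality. So $(x,\sigma'x)$ is $40\theta$-folded at $Y$. This pair is an $N_x$-translate of $(x,\sigma x)$. ∎

Thus, if $y^*\in Ny$ and $y^*\ne y$, there are $Y$ and $h\in N_Y\setminus\{1\}$ with
$$d_Y(y,hy^*)\le40\theta,\qquad F(y,hy^*)=F(h^{-1}y,y^*)<F(y,y^*).$$
We call $(Y,h)$ a *shortening pair* for $(y,y^*)$.

**Corollary 2.4.** *Let $(x,y)$ be reduced and let $y^*\in Ny$. If no $Y$ satisfies $d_Y(x,y^*)>10\theta$, then $y^*\in N_xy$.*

*Proof.* Replace $y^*$ by an $N_x$-translate minimizing $F(y,y^*)$. If $y^*\neq y$, take a shortening pair $(Y,h)$. By minimality, $x$ cuts $Y$. Then $d_Y(y,hx)\le50\theta$, a contradiction. ∎

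## 3. Quotient graphs and tame actions

A $\delta$-hyperbolic $G$-graph $X$ *carries* the system if its vertex set is $\Omega$ and the following hold for every $Y\in\mathcal Y$.

* **(C1)** Every vertex that does not cut $Y$ is within distance $1$ of $Y$.
* **(C2)** If all vertices of a geodesic $[x,y]$ cut $Y$, then $d_Y(x,y)\le\theta$.

Fix such a graph and let $\bar X=X/N$. Lifts of geodesics of $\bar X$ are geodesics. Suppose that a vertex $z$ of a path does not cut $Y$, and let $h\in N_Y$. We can *bend* the path by applying $h$ to the part after $z$. This does not change its image in $\bar X$.

**Lemma 3.1.** *The graph $\bar X$ is $\delta$-hyperbolic. If $(x,y)$ is reduced, then every geodesic from $\bar x$ to $\bar y$ lifts to a geodesic from $x$ to $y$. In particular $d(\bar x,\bar y)=d(x,y)$.*

*Proof.* Lift the three sides of a geodesic triangle consecutively, to a path from $x$ to some $x^*\in Nx$, with $F(x,x^*)$ minimal. If $x^*\ne x$, a shortening pair $(Y,h)$ has $d_Y(x,x^*)>3\theta$. By (C2) we can bend the path by $h$, contradicting minimality. So triangles lift, and hence they are $\delta$-slim.

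Similarly, lift a geodesic $[\bar x,\bar y]$ to a path from $x$ to $y^*$, with $F(y,y^*)$ minimal. If $y^*\ne y$, take a shortening pair $(Y,h)$. By minimality every vertex of the lift cuts $Y$. So $d_Y(y,hx)\le41\theta$, and $(x,y)$ is not reduced. ∎

Call a vertex $u$ *tight* for $(x,y)$ if no $Y$ satisfies both $d_Y(u,x)>4\theta$ and $d_Y(u,y)>4\theta$.

**Lemma 3.2.** *Every vertex $c$ of a geodesic $[x,y]$ is within distance $2$ of a vertex that is tight for $(x,y)$.*

*Proof.* Let $\mathcal B$ be the set of $Y$ with $d_Y(c,x)>3\theta$ and $d_Y(c,y)>3\theta$. If it is empty, take $c$. Otherwise let $u$ be its first element in the order from $x$ to $c$. Both $[x,c]$ and $[c,y]$ contain a vertex within distance $1$ of $u$, so $d(c,u)\le2$.

Suppose that $d_Z(u,x)$ and $d_Z(u,y)$ exceed $4\theta$. Then $d_u(x,Z)\le\theta$, so $d_u(c,Z)>\theta$, so $d_Z(c,u)\le\theta$. Hence $Z\in\mathcal B$ and $Z<u$, a contradiction. ∎

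Call $g\in G$ *folded* if $(g^{-1}Y,gY)$ is $\lambda$-folded at $Y$ for some $Y\in\mathcal Y$.

**Lemma 3.3.**

1. *Every coset $Ng$ contains an element that is not folded.*
2. *If $g$ is folded and $\mu$ is a marking, then $d_Z(g^{-1}\mu,g\mu)\ge L/2$ for some $Z$.*
3. *If $g$ is loxodromic on $X$ and is not folded, then $\bar g$ is loxodromic on $\bar X$.*

*Proof.* (1) By Lemma 2.2(2), the limit $|g|=\lim\ell(a,g^ka)/k$ exists and does not depend on $a\in\mathcal V$. Suppose that $d_Y(g^{-1}Y,hgY)\le\lambda$ with $h\in N_Y\setminus\{1\}$. Then $Y_i=g^iY$ is a chain, and Lemma 2.2(1) gives $|g|=\ell(Y,gY)+10\Theta$.

Let $\nu$ be the marking $(Y,g^{-1}Y)$. Apply Lemma 2.2(2) with middle point $Y$, and then with middle point $gY$. This gives
$$\ell(\nu,hg\nu)\le\ell(Y,g\nu)+2\Theta\le\ell(Y,gY)+4\Theta .$$
Hence $|hg|\le\ell(\nu,hg\nu)+2\Theta\le|g|-4\Theta$. Such a reduction can be repeated only finitely often.

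(2) With $Y_i$ as above, let $\mathcal I$ be the set of $i$ with $d_{Y_i}(\mu,Y_{i-1})>\theta$. If $i\in\mathcal I$, then $d_{Y_{i-1}}(\mu,Y_i)\le\theta$, so $i-1\in\mathcal I$. If $\mathcal I$ were $\mathbb Z$ or empty, then $d_{Y_i}(\mu,Y_0)>\theta$ for infinitely many $i$. So $\mathcal I$ has a largest element $i$. By equivariance, $d_{Y_i}(g\mu,Y_{i+1})\le\theta$ and $d_{Y_i}(g^{-1}\mu,Y_{i-1})\le\theta$. Take $Z=Y_i$.

(3) Fix a vertex $x$ and $k>0$. Put $x_\pm=g^{\pm j}x$, where $j$ is very large compared with $k$. By the Morse lemma and Lemma 3.2, there are vertices $u,v$, tight for $(x_-,x_+)$, within distance $C$ of $x$ and $g^kx$ respectively. Here $C$ does not depend on $j$ or $k$.

Suppose that $(u,v)$ is $70\theta$-folded at $Y$. Then $Y$ is within distance $1$ of $[u,v]$. So for large $j$, (C1) and (C2) give $d_Y(x_\pm,g^{-1}x_\pm)\le\theta$. By tightness, $(x_-,x_+)$ is $78\theta$-folded at $Y$. It follows that $d_{gY}(x_-,x_+)>3\theta$ as well. Also $gY\ne Y$, since $g$ is loxodromic.

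Suppose $Y<gY$ in the order from $x_-$ to $x_+$; the other case is symmetric. Then $d_Y(gY,x_+)\le\theta$ and $d_{gY}(x_-,Y)\le\theta$. The latter gives $d_Y(x_-,g^{-1}Y)\le2\theta$. So $(g^{-1}Y,gY)$ is $81\theta$-folded at $Y$, a contradiction.

Thus $(u,v)$ is reduced, and Lemma 3.1 gives $d(\bar x,\bar g^k\bar x)\ge d(x,g^kx)-4C$. ∎

The spinning family is *rigid* if the following holds. Whenever $g\in G$ fixes $Y\in\mathcal Y$ and some $w\in\Omega_Y$, and $(y,gy)$ is $41\theta$-folded at $Y$, there is $h\in N_Y$ with $d_Y(w,hy)\le\lambda$.

**Lemma 3.4.** *Suppose that the family is rigid. Let $(w,y)$ be $\lambda$-reduced, and let $\bar g\in G/N$ fix $\bar w$. Then $\bar g$ has a lift $g$ with $gw=w$ and $d(y,gy)=d(\bar y,\bar g\bar y)$.*

*Proof.* Choose a lift $g$ fixing $w$, and a lift $[y,y^*]$ of a geodesic $[\bar y,\bar g\bar y]$, with $F(gy,y^*)$ minimal. Suppose that $gy\ne y^*$, and take a shortening pair $(Y,h)$. Every vertex of $[y,y^*]$ cuts $Y$, since otherwise we could bend. Also $w$ cuts $Y$, since otherwise we could replace $g$ by $h^{-1}g$. So $d_Y(gy,hy)\le41\theta$. The pairs $(w,y)$ and $(w,gy)$ are reduced, and therefore
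$$d_Y(w,y)>10\theta,\qquad d_{g^{-1}Y}(w,y)=d_Y(w,gy)>10\theta .$$

Suppose that $gY\ne Y$. Compare $Y$ and $g^{-1}Y$ in the order from $w$ to $y$. For one choice of sign, the sequence $Z_i=g^{\pm i}Y$ satisfies $d_{Z_i}(w,Z_{i-1})\le\theta$ and $d_{Z_i}(w,Z_{i+1})>9\theta$ for all $i$. It is then a chain, and $d_{Z_i}(w,Z_0)>8\theta$ for all $i<0$. This contradicts (S2).

So $gY=Y$. By rigidity, $d_Y(w,h'y)\le\lambda$ for some $h'\in N_Y$. Since $(w,y)$ is $\lambda$-reduced, $h'=1$. Then $d_Y(y,gy)\le2\lambda<L-41\theta$, a contradiction. ∎

Put $\mathcal L(x,y)=\{Y:d_Y(x,y)>20\theta\}$.

**Lemma 3.5.** *Let $(x,y)$ be reduced. Every $\bar g\in\mathrm{St}_r(\bar x,\bar y)$ has a lift that either lies in $\mathrm{St}_r(x,y)$ or maps some element of $\mathcal L(x,y)$ into $\mathcal L(x,y)$.*

*Proof.* Choose a lift $g$, and lifts $[x,gx]$ and $[y,y^*]$ of geodesics $[\bar x,\bar g\bar x]$ and $[\bar y,\bar g\bar y]$, with $F(gy,y^*)$ minimal. If $gy=y^*$, we are done. Otherwise take a shortening pair $(Y,h)$. All vertices of both paths cut $Y$. If not, we could bend the second path by $h$, or bend the first by $h^{-1}$ and replace $g$ by $h^{-1}g$.

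So $d_Y(x,gx)\le\theta$ and $d_Y(gy,hy)\le41\theta$. The pairs $(x,y)$ and $(gx,gy)$ are both reduced. Hence both $d_Y(gx,gy)$ and $d_Y(x,y)$ exceed $20\theta$. Thus $g^{-1}Y$ and $Y$ lie in $\mathcal L(x,y)$. ∎

**Definition 3.6.** An action of a group $H$ on a hyperbolic graph is *tame* if:

* **(T1)** it is acylindrical;
* **(T2)** every element is loxodromic or fixes a vertex;
* **(T3)** there is $R$ such that, if $g\ne1$ fixes a vertex $w$, then $d(y,gy)\ge2d(w,y)-R$ for every vertex $y$.

The *data* of the action are $\delta$, $R$ and the acylindricity functions.

Lemmas 3.1, 3.3 and 3.4 give the following.

**Corollary 3.7.** *Suppose that the family is rigid, that $K\trianglelefteq G$ acts trivially on $X$, and that the action of $G/K$ satisfies (T2) and (T3). Then the action of $G/KN$ on $\bar X$ satisfies (T2) and (T3), with the same $R$.*

We will verify (T1) with the next criterion. A *transporter based at $w$* is a set of the form $\{g:gw=w'\}$.

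**Lemma 3.8.** *Let $H$ act on a $\delta$-hyperbolic graph and satisfy (T3). Suppose that for every $r$ there are integers $D,\beta$ with the following property. Whenever $d(x,y)=D$, the set $\mathrm{St}_r(x,y)$ is covered by $\beta$ sets, each a singleton or a transporter based within distance $2D$ of $x$. Then the action is acylindrical, with functions depending only on $\delta$, $R$ and $r\mapsto(D,\beta)$.*

*Proof.* Elements of $\mathrm{St}_r(x,y)$ move every vertex of $[x,y]$ by at most $3r+4\delta$. Take $D,\beta$ for this number, and suppose that $d(x,y)>5D+R$. Apply the hypothesis to the initial and final segments of length $D$. Base points from the two covers are more than $R$ apart. So by (T3), a set from the first cover meets a set from the second in at most one element. Hence $|\mathrm{St}_r(x,y)|\le\beta^2$. ∎

## 4. Burnside quotients of tame actions

**Theorem 4.1.** *Let $q$ be a power of an odd prime $p$. Let $G$ act on a hyperbolic graph $X$, and let $B,K$ be commuting normal subgroups of $G$. Assume that $K$ acts trivially, and that $H=G/K$ acts tamely, with constant $R$ in (T3). Assume that $B\cap K$, $G/BK$ and all vertex stabilizers in $H$ have exponent dividing $q$. Let $r,L_0\ge0$.*

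*Then there is a subgroup $N\le B$, normal in $G$, with the following properties.*

1. *The groups $G/KN$ and $B/N$ have $p$-power exponent.*
2. *We have $d(x,hx)>L_0$ for every vertex $x$ and every $h\in N\setminus\{1\}$.*
3. *Suppose that $g\in G\setminus K$ fixes a vertex $w$, and that $d(y,hgy)\le r$ for some $h\in N$. Then $d(w,h'y)\le(r+R)/2$ for some $h'\in N$.*

*Moreover, given $a,b\in G$ with $a$ loxodromic and $[a,b]\notin K$, we can arrange that:*

4. *the image of $\langle a,b\rangle$ in $G/KN$ is infinite.*

We will repeatedly rescale the graph, cone off the axes of short elements, and kill the $n$-th powers of those elements. The key point is that the data after each step are *absolute*: they do not depend on the data before the step.

### Loxodromic elements

Let $H$ be a group without involutions that acts tamely on $X$. For loxodromic $g$, let $E(g)$ be the stabilizer of its pair of fixed points at infinity. This group is virtually cyclic and self-normalizing [DGO, Lemma 6.5 and Corollary 6.6].

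A torsion element of $E(g)$ has odd order, so it commutes with a positive power of $g$. It then has an unbounded fixed set, so it is trivial by (T3). Thus $E(g)$ is infinite cyclic.

For $E=E(g)$, let $\mathrm{Ax}(E)$ be the set of vertices within distance $1$ of a $(1,20\delta)$-quasigeodesic joining the two fixed points. There is an absolute constant $C_0$ such that $\mathrm{Ax}(E)$ is $C_0\delta$-quasiconvex, and each $h\in E$ moves its points by at most $\tau(h)+C_0\delta$.

**Lemma 4.2.** *There are $\varepsilon>0$ and $D_0$, depending only on the data, such that:*

1. *every loxodromic $g$ has $\tau(g)\ge\varepsilon$;*
2. *for loxodromic $g$, every geodesic $[y,gy]$ passes within $D_0$ of $\mathrm{Ax}(E(g))$;*
3. *for every $s\geq 0$, if $d(x,y)\ge D_0+100s$, then $\mathrm{St}_s(x,y)$ is trivial or is contained in some $E(g)$.*

*Proof.* Part (1) is [Bow, Lemma 2.2].

For (2), choose $j$ with $j\varepsilon$ large compared with $\delta$. Then $[y,g^jy]$ passes uniformly close to the axis. It also lies in the $j\delta$-neighbourhood of $\bigcup_ig^i[y,gy]$. Since the axis is $g$-invariant, (2) follows.

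For (3), take $D_0>R$. By (T2) and (T3), nontrivial elements of $\mathrm{St}_s(x,y)$ are loxodromic. Away from the ends of $[x,y]$, each of them acts as a translation, up to an error bounded by an absolute multiple of $\delta$. This gives the following standard fact, for some $r_0$ depending only on $\delta$. If $g,h\in\mathrm{St}_s(x,y)$, then $[g,h]$ and its conjugates by $g$ and by $h$ move a vertex of $[x,y]$ by at most $r_0$, provided that the vertex is at least $20s+r_0$ from both ends.

First take $s=r_0$ and $g,h\in\mathrm{St}_s(x,y)$ with $g\neq1$. Let $\beta$ be the acylindricity bound for $r_0$. There is $D_1$, depending only on the data, such that if $d(x,y)\geq D_1$ then two of the elements $[g^i,h]$, $0\le i\le\beta$, coincide. Then $h$ commutes with a nontrivial power of $g$, so $h\in E(g)$.

Now let $s$ be arbitrary, and take $D_0\geq D_1+2r_0+2$. Suppose that $g,h\in \mathrm{St}_s(x,y)$ and $c=[g,h]\ne1$. By the first case, $c$ is loxodromic, and $gcg^{-1}$ and $hch^{-1}$ lie in $E(c)$. So $g$ and $h$ lie in the cyclic group $E(c)$, contradicting $c\ne1$. Thus the elements of $\mathrm{St}_s(x,y)$ commute, which proves (3). ∎

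### Rescaling and coning off

Fix an integer $m\geq16$ with $m\geq D_0+R+(C_0+4)\delta$. Let $X'$ have the same vertices as $X$, with an edge between any two at distance at most $m$. Its metric is $d'=\lceil d/m\rceil$. Let $\mathcal Y$ be the set of groups $E(g)$ whose generator $t$ has $\tau(t)\le m$.

The graph $X'$ is hyperbolic, and the axes are quasiconvex in it, with absolute constants. By Lemma 4.2(3), the $k$-neighbourhoods in $X'$ of the axes of two distinct elements of $\mathcal Y$ meet in a set of diameter at most $200k+202$.

Form $\hat X$ from $X'$ by adding each $Y\in\mathcal Y$ as a vertex, joined to all of $\mathrm{Ax}(Y)$. Write $\hat d$ for its metric. Every vertex other than $Y$ is declared to cut $Y$. For $x\neq y$, let $d_Y(x,y)$ be the diameter in $X'$ of the union of their closest point projections to $\mathrm{Ax}(Y)$. Here a cone vertex is projected through its axis.

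We use standard facts about cone-offs of separated quasiconvex sets; see [KR] and [ABMNR, Section 2]. They give an **absolute** constant $\theta$ such that:

* $\hat X$ is $\theta$-hyperbolic, and the $d_Y$ form a $\theta$-system carried by $\hat X$;
* $d_Y(x,y)\le\theta\,d'(x,y)$ for vertices $x,y$ of $X$;
* in $\hat X$, every geodesic of $X$ lies within $\theta$ of any geodesic of $\hat X$ with the same endpoints.

Let $\gamma$ be a geodesic of $\hat X$ between vertices $x,y$ of $X$. By (C2), the two neighbours on $\gamma$ of a cone vertex $Y$ are at $d'$-distance at most $d_Y(x,y)+2\theta$. Hence
$$d'(x,y)\le\Big(2\theta+\max_{Y\in\gamma}d_Y(x,y)\Big)\,\hat d(x,y),\tag{4.1}$$
where an empty maximum is zero.

**Lemma 4.3.** *The action of $H$ on $\hat X$ is tame, with absolute data.*

*Proof.* *(T3).* Let $g\ne1$ fix a vertex $w$ of $\hat X$, and let $y$ be a vertex of $X$. An $X$-geodesic $[y,gy]$ passes within $\hat d$-distance $2$ of $w$. This follows from (T3) in $X$ if $w\in X$, and from Lemma 4.2(2) if $w\in\mathcal Y$. Every cone vertex is adjacent to a vertex of $X$. So (T3) holds with $\hat R=2\theta+8$.

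*(T2).* The only case to check is that $g$ is loxodromic on $X$ and $E(g)\notin\mathcal Y$. By Lemma 4.2(3), its axis has uniformly bounded overlap with the axes of all $Y\in\mathcal Y$. So $\sup_{Y,k}d_Y(x,g^kx)<\infty$. By (4.1), $g$ is loxodromic on $\hat X$.

*(T1).* We use Lemma 3.8. Fix $r$, and put $r'=3r+4\theta$ and $s=11\theta r'$. Let $\gamma=[x,y]$ be a geodesic of $\hat X$ of length $D$, where $D$ is large in terms of $r$ and $\theta$ only. Call $Y$ *interior* if its distance from both $x$ and $y$ exceeds $r$.

Suppose that some interior $Y$ has $d_Y(x,y)>3\theta$. For $g\in\mathrm{St}_r(x,y)$, (C2) gives $d_{gY}(x,y)=d_Y(g^{-1}x,g^{-1}y)>\theta$. So $gY\in\gamma$, and $D+1$ transporters based at $Y$ suffice.

Suppose instead that there is no such $Y$. Choose vertices $u,v$ of $X$ on $\gamma$, more than $r+r'$ from both ends, with $\hat d(u,v)\ge100s+2$. By (C2), $d_Y(x,u)\le4\theta$ for every interior $Y$. Let $g\in\mathrm{St}_r(x,y)$, so that $\hat d(u,gu)\le r'$. If $Y$ lies on a geodesic $[u,gu]$, then $Y$ and $g^{-1}Y$ are interior. Therefore
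$$d_Y(u,gu)\le d_Y(u,x)+d_Y(x,gx)+d_{g^{-1}Y}(x,u)\le9\theta .$$
By (4.1), $d(u,gu)\le sm$. The same holds for $v$.

Since $d(u,v)\ge D_0+100sm$, Lemma 4.2(3) shows that $\mathrm{St}_r(x,y)$ is trivial or lies in a group $E=E(g)$. If $E\in\mathcal Y$, the set is trivial by (T3) in $\hat X$, because $D>r+\hat R$. Otherwise the generator of $E$ has translation length greater than $m$, so the set has at most $2s+1$ elements. ∎

### Proof of Theorem 4.1

*One step.* Let $n$ be a power of $p$ divisible by $q^2$. Suppose that $(G,B,K,X)$ is as in the theorem, except that the vertex stabilizers in $H$ are only assumed to have exponent dividing $n$. Then $H$ has no involutions, by (T2). Build $\hat X$ as above, and put $\lambda=100\theta$.

For $Y=\langle t\rangle\in\mathcal Y$, choose $b_Y\in B$ mapping to $t^q$, and put $N_Y=\langle b_Y^{n/q}\rangle$. The group $B\cap K$ is central in $B$ and has exponent dividing $n/q$. So $N_Y$ does not depend on the choices, and the family is equivariant. Let $N^+\le B$ be the subgroup it generates.

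Suppose that $n\varepsilon/m\ge L\ge100\lambda$. Then the family is $L$-spinning. It is also rigid. Indeed, an element fixing $Y$ and another vertex maps to an element of $Y$ with a bounded orbit on $\mathrm{Ax}(Y)$, so it lies in $K$. By Theorem 2.3,
$$d'(x,hx)\ge L/\theta-40\qquad\text{for all vertices }x\text{ of }X\text{ and all }h\in N^+\setminus\{1\}.\tag{4.2}$$

The action of $G/KN^+$ on $\hat X/N^+$ is tame with absolute data. Hyperbolicity, (T2) and (T3) follow from Lemma 3.1 and Corollary 3.7. Property (T1) follows from Lemmas 3.5, 3.8 and 4.3, since $\mathcal L(x,y)$ is contained in every geodesic $[x,y]$ of $\hat X$.

Vertex stabilizers in $G/KN^+$ still have exponent dividing $n$. Also $B\cap KN^+=(B\cap K)N^+$. So the quotient satisfies the hypotheses of this step again.

*Iteration.* Enlarge the initial data so that they dominate the absolute data. The same $\varepsilon$ and $m$ then work at every step. We take $m\ge r$. Fix a vertex $x$ and a number $\Lambda\ge16\theta+14$. If $a,b$ are given, require also that they move $x$ by at most $\Lambda$. Choose $L\ge100\lambda$ with $L/\theta-40>\max\{L_0,4\Lambda\}$, and then choose $n\geq Lm/\varepsilon$.

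Iterating gives normal subgroups $1=N_0\le N_1\le\dots\le B$, actions of $H_k=G/KN_k$ on graphs $X_k$, and equivariant maps $X_k\to X_{k+1}$ with $d_{k+1}\le\lceil d_k/m\rceil$. We use the same letters for vertices and their images. Let $N=\bigcup_k N_k$.

*Proof of (1).* For $g\in G$, we eventually have $d_k(x,gx)\le1$. Then $g^n$ is trivial in $H_{k+1}$. So $G/KN$ has exponent dividing $n$, and $B/N$ has exponent dividing $nq$.

*Proof of (2).* Apply (4.2) at the step where $h$ is killed. This shows in fact that every $h\in N\setminus\{1\}$ moves every vertex of $X$ by more than $\max\{L_0,4\Lambda\}$.

*Proof of (3).* Put $g_1=hg$. We show by descending induction on $k$ that $g$ equals an $N$-conjugate of $g_1$ in $G/N_k$. This holds for large $k$.

Assume it for $k+1$. After conjugating $g_1$ and translating $y$ by an element of $N$, we have $g=g_1$ in $G/N_{k+1}$ and $d(y,g_1y)\le r$. In particular $d_{k+1}(y,gy)\le1$. After a further such change by an element of $N_{k+1}$, the pair $(w,y)$ is $\lambda$-reduced in $\hat X_k$.

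The group $N_{k+1}/N_k$ acts freely on the vertices of $X_k$. So the lift given by Lemma 3.4 is $g$ itself, and hence $d_k(y,gy)\le m$. Now $g^{-1}g_1\in N_{k+1}/N_k$ moves $y$ by at most $2m$ in $X_k$. It is trivial by (4.2). This completes the induction.

The case $k=0$ shows that $g$ moves some vertex $h'y$, with $h'\in N$, by at most $r$. Now apply (T3) in $X$.

*Proof of (4).* The commutator $[a,b]$ moves $x$ by at most $4\Lambda$ and is not in $K$. By the proof of (2), it is nontrivial in every $H_k$. We show by induction that the image of $\langle a,b\rangle$ in $H_k$ contains a loxodromic element $g$ with $d_k(x,gx)\le\Lambda$. For $k=0$, take $a$.

Given such a $g$, it suffices to find $g'$ in the same subgroup that is loxodromic on $\hat X_k$ and has $d'(x,g'x)\le\Lambda$. Indeed, then $d_Y(g'^{-1}x,g'x)\le2\theta\Lambda<L/2$ for all $Y$, and Lemma 3.3(2),(3) apply.

If $E(g)\notin\mathcal Y$, take $g'=g$. Otherwise put $Y=E(g)$. As $Y$ is cyclic, some $c\in\{a,b\}$ lies outside it, and then $Y'=cY\ne Y$. Choose a power $g_1$ of $g$ with $4\theta m\le\tau(g_1)\le4\theta m+\Lambda$. Put $g_2=cg_1c^{-1}$ and $g'=g_2g_1$.

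We have $g'^{-1}Y'=g_1^{-1}Y'$ and $g'Y=g_2Y$. So
$$\dots,\ g'^{-1}Y',\ Y,\ Y',\ g'Y,\ g'Y',\ \dots$$
is a chain in which each term sees its two neighbours at distance at least $4\theta$. By (C2), a geodesic between two terms passes through all the intermediate terms. Hence $g'$ is loxodromic on $\hat X_k$.

By Lemma 4.2(2), $x$ is within $\Lambda+m$ of $\mathrm{Ax}(Y)$. So $d_k(x,g_1x)\le(4\theta+3)m+3\Lambda$, and $d_k(x,g'x)\le(8\theta+6)m+8\Lambda$. Thus $d'(x,g'x)\le8\theta+7+\Lambda/2\le\Lambda$, completing the induction.

So $\langle a,b\rangle$ has infinite image in every $H_k$. Since finite groups are finitely presented, its image in the direct limit $G/KN$ is infinite. ∎

## 5. The structure preserved by the induction

Fix an odd prime $p$. We may assume that $S$ is hyperbolic and contains an essential curve. In the remaining cases $\mathrm{Mod}(S)$ is finite, or $S$ is a torus, which we may puncture once.

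A *domain* is an isotopy class of an essential annulus, or of a complementary component of a multicurve other than a pair of pants. We include $S$ itself. Write $x\sqsubseteq y$ if $x=y$ or $x$ is a nonperipheral subsurface of $y$. Write $x\perp y$ if $x\ne y$ and they can be made disjoint. If $x$ and $y$ are neither nested nor orthogonal, they are *transverse*, written $x\pitchfork y$. We say that $x$ *cuts* $U$ if $x\pitchfork U$ or $x\sqsubsetneq U$.

Suppose that an element of $\mathrm{Mod}(S)[p]$ preserves a multicurve, possibly empty. Then it preserves each curve and each of its sides, and its restriction to each complementary component is trivial or of infinite order [Iva1, Chapter 1]. We refer to this as *purity*.

The next lemma is a variant of the colouring in [BBF] that introduces no $2$-torsion.

**Lemma 5.1.** *There is $\Gamma\trianglelefteq\mathrm{Mod}(S)$, of $p$-power index in $\mathrm{Mod}(S)[p]$, such that distinct domains in the same $\Gamma$-orbit are transverse.*

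*Proof.* There are finitely many $\mathrm{Mod}(S)$-orbits of pairs $(c,c')$ of distinct disjoint curves. The group $\pi_1S$ is conjugacy $p$-separable [Par]. So it has a characteristic finite $p$-quotient $Q$ in which $c$ is not conjugate to $c'^{\pm1}$, for every such pair.

Let $\Gamma$ be the kernel of $\mathrm{Mod}(S)[p]\to\mathrm{Out}(Q)$. The automorphisms of $Q$ that act trivially on $H_1(Q;\mathbb F_p)$ form a $p$-group, so the index is a power of $p$. If $g\in\Gamma$ and $gx$ is not transverse to $x$, then $g$ fixes each curve of $\partial x$. By purity, $gx=x$. ∎

Let $\Gamma_U$ be the subgroup of $\Gamma$ supported on $U$. For an annulus $A$, it is generated by a positive power $t_A$ of the Dehn twist. For nonannular $U$, let $\Gamma^U$ be the subgroup of $\Gamma$ supported outside $U$, including twists about $\partial U$.

Now let $G=\Gamma/M$ be any quotient, and let $\Omega$ be the set of $M$-orbits of domains. Two elements of $\Omega$ are nested, or orthogonal, if they have representatives that are. Otherwise they are transverse. Cutting is defined as before. Let $G_U$ and $K_U$ be the images of $\Gamma_U$ and $\Gamma^U$. The following facts hold automatically.

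* Nesting is a partial order, and $x\sqsubseteq y\perp z$ implies $x\perp z$.
* Distinct elements of a $G$-orbit are transverse, and orthogonal elements are not nested. Both statements follow from Lemma 5.1.
* There are finitely many $G$-orbits of elements and of orthogonal pairs.
* $G_U$ fixes every element that does not cut $U$. The group $K_U$ commutes with $G_U$ and fixes every element nested in $U$.
* If $V\sqsubseteq U$, then $G_V\le G_U$. If $V\perp U$, then $G_V$ commutes with $G_U$, and $G_V\le K_U$ when $U$ is nonannular.

For nonannular $U$, put $H_U=\mathrm{Stab}_G(U)/K_U$.

**Definition 5.2.** A *stage* is such a quotient $G$ together with an invariant set of *live* elements of $\Omega$. This set contains $S$ and is closed upwards under nesting. The other elements are *dead*. We require the following, for some constant $\theta$ and with all structure $G$-equivariant.

**(H1)** If $U$ is dead, then $G_U$ has $p$-power exponent.

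**(H2)** For live $U$, the set $\Omega_U$ of elements cutting $U$ is nonempty and has a pseudometric $d_U$ such that:

* (a) if $x,y\in\Omega_U$ are not transverse, then $d_U(x,y)\le\theta$;
* (b) if $U\pitchfork V$ are live and $d_U(x,V)>\theta$, then $d_V(x,U)\le\theta$. Here $x$ cuts $V$ by (a).

**(H3)** For a live annulus $A$, there is an antisymmetric function $\mathrm{tw}_A:\Omega_A^2\to\mathbb R$ such that $|\mathrm{tw}_A|$ differs from $d_A$ by at most $\theta$, and
$$|\mathrm{tw}_A(x,y)+\mathrm{tw}_A(y,z)-\mathrm{tw}_A(x,z)|\le\theta,\qquad \mathrm{tw}_A(x,t_A^kx)\ge k-\theta\quad(k\ge0).$$
For each annulus $A'\perp A$, some element cuts $A$ but not $A'$.

**(H4)** For live nonannular $U$, there is a $\theta$-hyperbolic graph $X_U$ with vertex set $\{x:x\sqsubsetneq U\}$, satisfying the following.

* (a) Distinct nontransverse vertices are adjacent. The graph distance differs from $d_U$ by at most $\theta$.
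* (b) If $V\sqsubsetneq U$ is live and all vertices of a geodesic $[x,y]$ cut $V$, then $d_V(x,y)\le\theta$.
* (c) Every $x\in\Omega_U$ has a *shadow*. This is a vertex $x'$ with $d_U(x,x')\le\theta$ such that, for every live $V\sqsubsetneq U$ cut by $x'$, the element $x$ cuts $V$ and $d_V(x,x')\le\theta$.
* (d) For each vertex $z$ there are at most $\theta$ vertices such that every vertex not cut by $z$ is nested in one of them.

**(H5)** For live nonannular $U$, the group $H_U$ acts tamely on $X_U$ and contains a loxodromic element.

**(H6)** There is a power $q$ of $p$ such that the following holds for live nonannular $U$ and $g\in\mathrm{Stab}_G(U)$.

* We have $g^q\in G_UK_U$.
* If $g$ fixes a vertex of $X_U$, then $g^q\in K_U\prod G_V$ for some pairwise orthogonal $V\sqsubsetneq U$.
* If $g\in G_U\cap K_U$, then $g^q\in\prod G_A$ for some pairwise orthogonal annuli $A$.

**Proposition 5.3.** *The group $\Gamma$, with every domain live, is a stage.*

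*Proof.* Join two vertices of $X_U$ if they are not transverse. When $U$ has complexity one, use the Farey edges instead. Then $X_U$ is equivariantly quasi-isometric to the curve graph of $U$, so it is hyperbolic [MM1].

For $x\ne y$, let $d_U(x,y)$ be the diameter of the union of the subsurface projections of $\partial x$ and $\partial y$. It is measured in $X_U$, or in the annular arc graph. Let $\mathrm{tw}_A(x,y)$ be the midpoint of the range of the algebraic intersection numbers between the projected arcs.

Axioms (H2a), (H3) and (H4a) are basic properties of these projections [MM2, Section 2]. Axiom (H2b) is Behrstock's inequality [Beh], and (H4b) is the bounded geodesic image theorem [MM2]. Any curve in the projection of $\partial x$ to $U$ is a shadow, since it is a component of $\partial x$ or is obtained by surgery on an arc of $\partial x\cap U$. For (H4d), take $z$, its boundary annuli that are nonperipheral in $U$, and its complementary domains in $U$.

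The action of $H_U$ is acylindrical by [Bow]; see also [BHS, Corollary 14.4]. Purity and the Nielsen–Thurston classification give (T2), and show that $H_U$ is torsion-free.

For (T3), let $g\ne1$ fix $w$, and let $t$ be the Gromov product of $y$ and $gy$ at $w$. The Gromov product of $y$ and $g^ky$ at $w$ is at least $t-kC$, where $C$ depends only on the hyperbolicity constant. So for any $\beta$, the distinct elements $1,g,\dots,g^\beta$ fix $w$ and move a point of $[w,y]$ at distance about $t-\beta C$ from $w$ by a uniformly bounded amount. Acylindricity now bounds $t$.

For (H6), suppose that $g\in\Gamma$ preserves a multicurve. By purity, $g$ is a product of commuting mapping classes $g_W$, supported on the complementary domains and on the annuli of the multicurve. On $H_1(S;\mathbb F_p)$, the map $g_W-1$ takes values in the image of $H_1(W;\mathbb F_p)$, and it vanishes on that image. So $g_W^p\in\mathrm{Mod}(S)[p]$. Hence $g_W^q\in\Gamma_W$ for $q=p\,[\mathrm{Mod}(S)[p]:\Gamma]$. This gives all three assertions, since $\Gamma_U\cap\Gamma^U$ consists of multitwists about $\partial U$. ∎

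**Lemma 5.4.** *Assume (H2) and (H4). Let $x,y$ cut a live nonannular $U$. Only finitely many live $V\sqsubsetneq U$ have $d_V(x,y)>3\theta$. Among these, the number with $d_W(x,y)\le T$ for all $V\sqsubsetneq W\sqsubseteq U$ is bounded in terms of $T$, $\theta$ and $S$.*

*Proof.* Join shadows of $x$ and $y$ by a geodesic of $X_U$. Its length is at most $d_U(x,y)+3\theta$. By (H4b,c), each such $V$ fails to be cut by some vertex of this geodesic. By (H4d), each $V$ is nested in one of at most $\theta(d_U(x,y)+3\theta+1)$ vertices $W$. Such a $W$ is live and is cut by $x$ and $y$. Now induct on the complexity of $U$. ∎

Tripling $\theta$ preserves the axioms. So from now on we may assume that, for every orbit $\mathcal Y\ne\{S\}$ of live elements, $(G,\Omega,\mathcal Y)$ is a $\theta$-system.

## 6. Filling one orbit

**Proposition 6.1.** *Consider a stage. Let $\mathcal Y\neq\{S\}$ be the orbit of a minimal live element, and let $\lambda\ge100\theta$. Let $N_Y\le G_Y$ be a rigid $L$-spinning family. Assume:*

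**(D)** *for every live annulus $A\notin\mathcal Y$, we have $\mathrm{tw}_A(x,hy)=\mathrm{tw}_A(x,y)$ whenever $h\in N_Y$ and $Y\perp A$.*

*In $\Omega/N$, declare the images of the live elements outside $\mathcal Y$ to be live. If $L$ is large enough, then $G/N$ satisfies (H2)–(H6). Moreover, finitely many prescribed loxodromic elements of groups $H_U$, with $U\notin\mathcal Y$ live, remain loxodromic.*

*The lower bound on $L$ may depend on $\lambda$ and on the prescribed elements. It does not otherwise depend on the functions $d_A,\mathrm{tw}_A$ for annuli $A\notin\mathcal Y$.*

*Proof.* In this proof, $U,V,W$ denote live elements outside $\mathcal Y$. If one of them cuts $Y\in\mathcal Y$, then it is transverse to $Y$, by minimality.

**Step 1: graphs and stabilizers.** By Corollary 2.4 and (H2a),
$$\text{a reduced pair }(x,y)\text{ is in the same relation as }(\bar x,\bar y).\tag{6.1}$$
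Also, if $x\sqsubsetneq U$ cuts $Y\in\mathcal Y$, then
$$Y\sqsubsetneq U,\quad\text{or else}\quad U\text{ cuts }Y\text{ and }d_Y(x,U)\le\theta.\tag{6.2}$$

Let $U$ be nonannular. The graph $X_U$ carries the $\theta$-system formed by $\mathrm{Stab}_G(U)$, the vertices of $X_U$, and the elements $Y\sqsubsetneq U$ of $\mathcal Y$. Put
$$N'=\langle N_Y:Y\sqsubsetneq U\rangle\le G_U,\qquad N''=\langle N_Y:Y\perp U\rangle\le K_U .$$
By Theorem 2.3, $\mathrm{Stab}_N(U)=N'N''$. So $H_{\bar U}=\mathrm{Stab}_G(U)/K_UN'$.

By (6.2), a pair of vertices of $X_U$ can be $\lambda$-folded only at some $Y\sqsubsetneq U$. So vertices in the same $N$-orbit are in the same $N'$-orbit, and we can define $X_{\bar U}=X_U/N'$.

Lemma 3.1 and Corollary 3.7 give hyperbolicity, (T2) and (T3). By (S2) and Lemma 3.3(2),(3), a given loxodromic element remains loxodromic when $L$ is large. We include among the prescribed elements one for each orbit of $U$.

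Any two vertices of $X_{\bar U}$ lift to a reduced pair in $X_U$. So (6.1) gives the adjacency statement in (H4a), and also (H4d).

For (H6), an element fixing $\bar U$ and a vertex of $X_{\bar U}$ has a lift fixing $U$ and a vertex of $X_U$. Also $G_{\bar U}\cap K_{\bar U}$ is the image of $G_U\cap K_U$, because $\mathrm{Stab}_N(U)=N'N''$. So (H6) passes to the quotient.

**Step 2: projections.** Let $\bar x$ cut $\bar U$, so that every representative $x$ cuts $U$. Call $x$ *$U$-reduced* if $(U,x)$ is reduced. Define a pseudometric on $\Omega_U$ by
$$d^N_U(x,y)=\inf_{\sigma\in N_U}d_U(x,\sigma y).$$

We claim that two $U$-reduced representatives $x,x^*$ of $\bar x$ satisfy $d_U^N(x,x^*)\le2\theta$. Translate $x^*$ by $N_U$ so as to minimize $F(x,x^*)$. If $x\ne x^*$, take a shortening pair $(Y,h)$. By minimality, $U$ cuts $Y$. Since both representatives are $U$-reduced, both $d_Y(U,x)$ and $d_Y(U,x^*)$ exceed $\theta$. By (H2b), both $x$ and $x^*$ are within $\theta$ of $Y$ in $d_U$. This proves the claim.

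For $\bar x\ne\bar y$, let $d_{\bar U}(\bar x,\bar y)$ be the supremum of $d^N_U(x,y)$ over $U$-reduced representatives. Set it equal to zero when $\bar x=\bar y$. This is an equivariant pseudometric, and
$$|d_{\bar U}(\bar x,\bar y)-d^N_U(x,y)|\le4\theta\qquad\text{for $U$-reduced }x,y.\tag{6.3}$$
Vertices of $X_U$ are $U$-reduced, so the rest of (H4a) follows.

For an annulus $A$, let $\mathrm{tw}_{\bar A}(\bar x,\bar y)$ be the midpoint of the range of $\mathrm{tw}_A(x,y)$ over $A$-reduced representatives. By (D), $d_A^N\ge d_A-2\theta$, so this range has length bounded in terms of $\theta$. Since $t_A$ preserves $A$-reducedness, the inequalities in (H3) pass to the quotient.

Up to the action of $G$, finitely many elements $x$ witness that the sets $\Omega_A$ are nonempty and that the last sentence of (H3) holds. For large $L$ the corresponding pairs $(A,x)$ are reduced. By (6.1), these elements remain witnesses.

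**Step 3: (H2a) and (H4b).** Let $\bar x,\bar y$ cut $\bar V$. Suppose either that they are not transverse, or that $V\sqsubsetneq U$ and they are joined by a geodesic of $X_{\bar U}$ whose vertices all cut $\bar V$.

Choose $V$-reduced representatives $x,y$, taken in $X_U$ in the second case. Lift the nontransverse pair, or the geodesic, starting at $x$. The lift ends at some $y^*\in Ny$. Make these choices so that $F(y,y^*)$ is minimal.

If $y=y^*$, then $d_V(x,y)\le\theta$. Otherwise take a shortening pair $(Y,h)$; in the second case $Y\sqsubsetneq U$. By minimality, $V$ and all elements of the lift cut $Y$. So $d_Y(y,hx)\le41\theta$. As in Step 2, both $d_Y(V,x)$ and $d_Y(V,y)$ exceed $\theta$, and hence $d_V(x,y)\le2\theta$. Now apply (6.3).

**Step 4: (H2b).** Let $\bar U\pitchfork\bar V$, and let $\bar x$ cut both. Choose $(U,V)$ reduced. Choose a $U$-reduced representative $x$ and a $V$-reduced representative $x^*$, with $F(x,x^*)$ minimal. By (6.3), it suffices to prove that
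$$\min\{d_U(x,V),\,d_V(x^*,U)\}\le2\theta .$$
This is clear if $x=x^*$. Otherwise take a shortening pair $(Y,h)$. By minimality, $U$ and $V$ cut $Y$. The pairs $(x,U)$, $(U,V)$ and $(V,x^*)$ are reduced, so at least two of them have $d_Y$-distance greater than $\theta$.

If the first two do, then $x$ and $V$ are within $\theta$ of $Y$ in $d_U$. The case of the last two is symmetric. If the first and third do, then $d_U(x,Y)\le\theta$ and $d_V(x^*,Y)\le\theta$. We then conclude from $\min\{d_U(Y,V),d_V(Y,U)\}\le\theta$.

**Step 5: (H4c).** Given $\bar x$ cutting $\bar U$, choose $x$ with $(U,x)$ $\lambda$-reduced, and let $x'$ be a shadow of $x$. We show that $\bar x'$ is a shadow of $\bar x$. By (6.3), $d_{\bar U}(\bar x,\bar x')\le5\theta$.

Suppose that $\bar x'$ cuts a live $\bar V\sqsubsetneq\bar U$. Choose $V\sqsubsetneq U$ with $(V,x')$ $\lambda$-reduced. Translate $x$ by $N_U\cap N_{x'}$ so as to minimize $F(V,x)$. This preserves the properties of $x$ chosen above.

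Suppose that $(V,x)$ is $70\theta$-folded at $Y$. Since $(U,x)$ is $\lambda$-reduced, (6.2) gives $Y\sqsubsetneq U$. If $x'$ cuts $Y$, then $(V,x')$ is $71\theta$-folded, which is impossible. So $N_Y$ fixes both $U$ and $x'$, contradicting minimality.

Thus $(V,x)$ is reduced. Since $x$ cuts $V$, (6.1) shows that $\bar x$ cuts $\bar V$. By (6.3), $d_{\bar V}(\bar x,\bar x')\le5\theta$.

This proves (H2)–(H4) for the quotient, with some constant $\bar\theta$.

**Step 6: acylindricity.** We first show that large projections survive. If $(x,y)$ is $\lambda$-reduced and $d_W(x,y)>2\theta$, then $\bar x$ and $\bar y$ cut $\bar W$, and
$$d_{\bar W}(\bar x,\bar y)\ge d_W(x,y)-10\theta.\tag{6.4}$$

Indeed, suppose that $d_Y(W,x)>\theta$. Then $d_W(x,Y)\le\theta$, so $d_W(y,Y)>\theta$, so $d_Y(y,W)\le\theta$. It follows that $x$ is $W$-reduced, and likewise $y$. For annular $W$, (6.4) now follows from (6.1), (6.3) and (D). For nonannular $W$, shadows $x',y'$ in $X_W$ form a $(\lambda-2\theta)$-reduced pair, by (6.2) and (H4c). By Lemma 3.1, their distance is preserved in $X_{\bar W}$. So $d^N_W(x,y)\ge d_W(x,y)-6\theta$, and (6.4) follows.

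We now check the criterion of Lemma 3.8 for $X_{\bar U}$. Fix an integer $r$, and put $r'=3r+4\theta+4$. Let $\bar x,\bar y$ be at distance $D$. Lift them to a $\lambda$-reduced pair $(x,y)$ in $X_U$, and lift a geodesic between them to $[x,y]$. Let $\gamma$ be obtained from $[x,y]$ by removing $r+20$ edges at each end.

By Lemma 3.2, choose vertices $u,v$, tight for $(x,y)$, within distance $2$ of the ends of $\gamma$. Then $\mathrm{St}_r(\bar x,\bar y)\subset\mathrm{St}_{r'}(\bar u,\bar v)$. We fix $D$ so large that acylindricity of $H_U$ bounds $|\mathrm{St}_{r'}(u,v)|$.

By (H4a,b), every $Y\in\mathcal L(u,v)$ is within distance $3$ of $\gamma$, so it is cut by $x$ and $y$. Tightness gives $d_Y(x,y)>12\theta$, and it also shows that $(u,v)$ is reduced. Put $T=10\bar\theta+10\theta$.

*Case 1: every live vertex $W\notin\mathcal Y$ within distance $4$ of $\gamma$ has $d_W(x,y)\le T$.* This applies to every $W$ with $Y\sqsubsetneq W\sqsubsetneq U$ for some $Y\in\mathcal L(u,v)$. So Lemma 5.4 bounds $|\mathcal L(u,v)|$ independently of $x,y$. Lemma 3.5 then gives the required cover of $\mathrm{St}_{r'}(\bar u,\bar v)$.

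*Case 2: some such $W$ has $d_W(x,y)>T$.* By (6.4), $d_{\bar W}(\bar x,\bar y)>10\bar\theta$. Choose a vertex $\bar W_1\sqsupseteq\bar W$ of $X_{\bar U}$ that is maximal with this property.

Every vertex $\bar V\sqsupseteq\bar W_1$ is at distance at least $r+15$ from $\bar x$ and $\bar y$. So for $\bar g\in\mathrm{St}_r(\bar x,\bar y)$, (H4b) gives
$$|d_{\bar g\bar V}(\bar x,\bar y)-d_{\bar V}(\bar x,\bar y)|\le2\bar\theta .$$
Thus the projection distance at $\bar g\bar W_1$ exceeds $3\bar\theta$, while at every vertex properly containing it the projection distance is at most $12\bar\theta$. Lemma 5.4, applied in the quotient, leaves boundedly many possibilities for $\bar g\bar W_1$. So boundedly many transporters based at $\bar W_1$ cover $\mathrm{St}_r(\bar x,\bar y)$.

Lemma 3.8 now gives (T1), which completes the proof of (H5). ∎

## 7. Correcting the twisting functions

Hypothesis (D) is vacuous once all annuli are dead. We now show how to arrange it when $\mathcal Y$ consists of annuli. The construction is modelled on the counting quasimorphisms of [BF].

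First note a consequence of (H3). If $g$ fixes a live annulus $A$ and some $w\in\Omega_A$, then $\mathrm{tw}_A(w,gy)=\mathrm{tw}_A(w,y)$. Hence
$$|\mathrm{tw}_A(y,gy)|\le\theta\quad\text{and}\quad d_A(y,gy)\le2\theta\qquad\text{for all }y\in\Omega_A.\tag{7.1}$$
By the last sentence of (H3), this applies to every $g\in G_{A'}$, for an annulus $A'\perp A$.

**Proposition 7.1.** *Consider a stage with constant $\theta$, and an orbit $\mathcal Y$ of live annuli. Let $N_Y=\langle t_Y^n\rangle$, where $n$ is large in terms of $\theta$. The functions $\mathrm{tw}_A$ and $d_A$, for live annuli $A\notin\mathcal Y$, can be changed so that we obtain a stage satisfying (D). Its constant depends only on $\theta$, and not on $n$.*

*Proof.* The letter $C$ denotes constants depending only on $\theta$. Fix a live annulus $A\notin\mathcal Y$, and let $\mathcal Y^A=\{Y\in\mathcal Y:Y\perp A\}$. Call a pair $x,y\in\Omega_A$ *quiet* if no $Y\in\mathcal Y^A$ has $d_Y(x,y)>10\theta$. We will construct a new twisting function that agrees with the old one on quiet pairs. If $\mathcal Y^A$ is empty, no change is needed.

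**Step 1: a cost function.** Apply Section 2 to the system $(\mathrm{Stab}_G(A),\Omega,\mathcal Y^A)$, with $\lambda=10^5\theta$. Write $N^A$ for the group generated by its spinning family. Consider only markings whose first entry cuts $A$, and evaluate $\mathrm{tw}_A$ on first entries. Put
$$c(\mu,\nu)=\inf_{\sigma\in N^A}\big(\ell(\mu,\sigma\nu)+\mathrm{tw}_A(\mu,\sigma\nu)\big).$$
This is invariant under $N^A$ in each variable. By Lemma 2.2(2) and (H3),
$$c(\mu,\nu)\le c(\mu,\omega)+c(\omega,\nu)+C.\tag{7.2}$$

A move as in Lemma 2.2(3) lowers $\ell$ by at least $8\Theta$. By (7.1), it changes $\mathrm{tw}_A$ by at most $2\theta$. So the infimum can be taken over $\lambda$-reduced pairs $(\mu,\sigma\nu)$.

Suppose that the first entries $x,y$ of $\mu,\nu$ form a quiet pair. If $(\mu,\sigma\nu)$ is $\lambda$-reduced, then so is $(x,\sigma y)$. By Corollary 2.4, $\mathrm{tw}_A(x,\sigma y)=\mathrm{tw}_A(x,y)$. So in this case
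$$c(\mu,\nu)=\inf_{\sigma\in N^A}\ell(\mu,\sigma\nu)+\mathrm{tw}_A(x,y).\tag{7.3}$$
In particular $c(\mu,\mu)=0$. By (7.2), $c$ is therefore always finite.

**Step 2: centres.** We claim that for any $\mu_1,\mu_2,\mu_3$ there is a marking $\omega$ such that
$$|c(\mu_i,\mu_j)-c(\mu_i,\omega)-c(\omega,\mu_j)|\le C\qquad\text{for all }i\ne j.\tag{7.4}$$

Let $P$ be the projection complex on $\mathcal Y^A$ together with our markings. By (B3), it carries a $222\theta$-system. So Lemma 3.1 applies to $P$ and to its $\lambda$-reduced pairs. In particular $P/N^A$ is hyperbolic with an absolute constant.

Every $Y\in\mathcal Y^A$ is adjacent to a marking $(x,Y,\dots)$, where $x$ cuts $A$ but not $Y$. So there is a marking $\omega$ whose image is within $C$ of all three sides of a geodesic triangle with vertices $\bar\mu_1,\bar\mu_2,\bar\mu_3$.

Choose a $\lambda$-reduced pair $(\mu_i,\sigma\mu_j)$ that realizes $c(\mu_i,\mu_j)$ to within $1$. The corresponding side lifts to a geodesic joining this pair. So some $\omega^*\in N^A\omega$ is within $C$ of a vertex of the standard path from $\mu_i$ to $\sigma\mu_j$. The function $\ell$ vanishes on edges of $P$, so Lemma 2.2(1),(2) give
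$$\ell(\mu_i,\omega^*)+\ell(\omega^*,\sigma\mu_j)\le\ell(\mu_i,\sigma\mu_j)+C.$$
With (H3) and (7.2), this proves (7.4).

**Step 3: the new function.** Put
$$\widetilde{\mathrm{tw}}(\mu,\nu)=\tfrac12\big(c(\mu,\nu)-c(\nu,\mu)\big).$$
By (7.4), $\widetilde{\mathrm{tw}}(\mu_i,\mu_j)$ is within $C$ of $\widetilde{\mathrm{tw}}(\mu_i,\omega)-\widetilde{\mathrm{tw}}(\mu_j,\omega)$. So $\widetilde{\mathrm{tw}}$ is additive up to an error $C$. By (7.3), it equals $\mathrm{tw}_A(x,y)$ when the first entries $x,y$ are quiet. In particular it vanishes when they coincide.

For $x,y\in\Omega_A$, the values of $\widetilde{\mathrm{tw}}$ on markings with first entries $x,y$ therefore range over an interval of length at most $C$. Let $\widetilde{\mathrm{tw}}_A(x,y)$ be the midpoint of this range. For $x\ne y$, put $\tilde d_A(x,y)=|\widetilde{\mathrm{tw}}_A(x,y)|+C$, with $C$ large enough to give a pseudometric. For all other live $U$, put $\tilde d_U=d_U$.

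The construction is equivariant and satisfies (D). The pair $(x,t_A^kx)$ is quiet, by (7.1) applied to each $Y\in\mathcal Y^A$. So (H3) holds. On quiet pairs we have $\tilde d_A\le d_A+C$.

**Step 4: the other axioms.** Only (H2), (H4b) and (H4c) are affected. Nontransverse pairs are quiet, so (H2a) holds.

Next, for live $V\pitchfork W$,
$$d_V(x,W)>2\theta\quad\Longrightarrow\quad\tilde d_W(x,V)\le C.\tag{7.5}$$
Indeed $d_W(x,V)\le\theta$. Suppose that $W$ is a modified annulus and that $V$ cuts $Y\in\mathcal Y^W$. Then $d_V(x,Y)>\theta$ by (H2a), so $d_Y(x,V)\le\theta$. Thus $(x,V)$ is quiet, which proves (7.5).

*(H2b).* Let $V\pitchfork W$, with $\tilde d_V(x,W)$ large in terms of $\theta$. If $d_V(x,W)>2\theta$, use (7.5). Otherwise $V$ is a modified annulus and $(x,W)$ is not quiet. So $d_Y(x,W)>10\theta$ for some $Y\in\mathcal Y^V$. Then $\tilde d_W(x,Y)\le C$ by (7.5), and $\tilde d_W(Y,V)\le C$ by (H2a).

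*(H4b).* Consider a geodesic in $X_U$ whose vertices all cut a modified annulus $A\sqsubsetneq U$. By (6.2) and the old (H4b), the endpoints of a subsegment are quiet unless one of its interior vertices fails to cut some $Y\in\mathcal Y^A$ with $Y\sqsubsetneq U$. Such a vertex is within distance $2$ of $A$, so there are at most five of them. Cutting at these vertices gives at most six subsegments. The endpoints of each are quiet and have $d_A$-distance at most $\theta$.

*(H4c).* Let $x$ cut a live nonannular $U$. If no $Y\in\mathcal Y$ has $d_Y(x,U)>3\theta$, put $u=x$. Otherwise let $u$ be the last such $Y$ in the order from $x$ to $U$. As in Lemma 3.2, no $Y\in\mathcal Y$ has $d_Y(u,U)>4\theta$.

Let $u'$ be an old shadow of $u$. We show that it is a new shadow of $x$. First, $d_U(x,u')\le2\theta$. By (6.2) and the old (H4c), no $Y\in\mathcal Y$ has $d_Y(u,u')>5\theta$. So if $u'$ cuts a live $V\sqsubsetneq U$, then $u$ cuts $V$ and $\tilde d_V(u,u')\le C$.

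If $u\ne x$, then $u\pitchfork U$, so $u\pitchfork V$ and $d_u(x,V)>2\theta$. Hence $x$ cuts $V$, and (7.5) gives $\tilde d_V(x,u)\le C$. ∎

## 8. Proof of Theorems A and B

The group $J\cap\Gamma$ is not virtually abelian. By the structure theory of pure subgroups [Iva1], it preserves a nonannular domain $U_0$, and its restriction to $U_0$ contains two independent pseudo-Anosov elements. Taking large powers, we find $a,b\in J\cap\Gamma$ such that $a$ and $[a,b]$ are loxodromic on $X_{U_0}$.

Start with the stage of Proposition 5.3. As long as some element other than $S$ is live, let $\mathcal Y$ be a live orbit of least complexity, taking annuli first. We construct a new stage in which $\mathcal Y$ is dead. While $U_0$ stays live, we keep $a$ and $[a,b]$ loxodromic on its graph.

*Annular orbits.* Put $N_Y=\langle t_Y^n\rangle$, where $n$ is a large power of $p$. This family is $(n-2\theta)$-spinning by (H3). It is rigid, because (7.1) shows that the situation in the definition of rigidity never occurs.

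Apply Proposition 7.1. The new constant does not depend on $n$, and the functions $d_Y$ for $Y\in\mathcal Y$ are unchanged. So Proposition 6.1 applies when $n$ is large. The image of $G_Y$ has order dividing $n$, so (H1) holds as well.

*Nonannular orbits.* All annuli are now dead, as is everything properly nested in $Y\in\mathcal Y$. By (H1), (H5) and (H6), Theorem 4.1 applies to $\mathrm{Stab}_G(Y)$ acting on $X_Y$, with $B=G_Y$ and $K=K_Y$. Take $r=44\theta$ and $L_0=L+3\theta$. If $U_0\in\mathcal Y$, take $Y=U_0$ and require conclusion (4) for $a,b$.

We obtain a subgroup $N_Y\le G_Y$, normal in $\mathrm{Stab}_G(Y)$. Conjugating it gives a family indexed by $\mathcal Y$. By conclusion (2) applied to shadows, this family is $L$-spinning.

We check that it is rigid for $\lambda=100\theta+R$, where $R$ is the constant in (T3) for $X_Y$. Note that $\lambda$ does not depend on $L$. Let $g$ fix $Y$ and $w\in\Omega_Y$, and suppose that $d_Y(y,hgy)\le41\theta$ with $h\in N_Y\setminus\{1\}$. Let $w',y'$ be shadows of $w,y$.

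If $g\in K_Y$, then $d_Y(y,gy)\le2\theta$, which is impossible. So $g\notin K_Y$. Every power of $g$ moves $w'$ by at most $3\theta$ in $X_Y$. By (T2) and (T3), $g$ fixes a vertex $w_0$ with $d(w_0,w')\le(3\theta+R)/2$. Also $d(y',hgy')\le44\theta$. So conclusion (3) gives $h'\in N_Y$ with $d(w_0,h'y')\le(44\theta+R)/2$. Hence $d_Y(w,h'y)\le\lambda$, as required.

Thus Proposition 6.1 applies when $L$ is large, and conclusion (1) gives (H1).

*The last step.* There are finitely many orbits, so we reach a stage in which only $S$ is live. Here $K_S=1$ and $G_S=G$. Apply Theorem 4.1 to $G$ acting on $X_S$, requiring conclusion (4) if $U_0=S$. This gives a quotient $Q$ of $\Gamma$ of exponent $p^j$, for some $j$.

*The image of $\langle a,b\rangle$ in $Q$ is infinite.* If $U_0=S$, this is conclusion (4). Suppose that $U_0\ne S$.

At the step where $U_0$ dies, Theorem 2.3 shows that the stabilizer of $U_0$ in the kernel is exactly $N_{U_0}$. So by conclusion (4), $\langle a,b\rangle$ has infinite image in the new group $H_{U_0}$.

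At each later filling, a live $Y$ is not nested in the dead element $U_0$. So if $U_0$ does not cut $Y$, then $Y\perp U_0$. By Theorem 2.3, the stabilizer of $U_0$ in the kernel therefore lies in $K_{U_0}$, and $H_{U_0}$ does not change.

At the last step, the kernel acts freely on the vertices of $X_S$. So the stabilizer of $U_0$ embeds in $Q$, and the assertion follows.

We have shown that $J\cap\Gamma$ has infinite image in $\Gamma/\Gamma^{p^j}$. If $n$ is a multiple of $p^j[\mathrm{Mod}(S):\Gamma]$, then $\mathrm{Mod}(S)^n\le\Gamma^{p^j}$. This proves Theorem A. Since $\Gamma$ is normal of $p$-power index in $\mathrm{Mod}(S)[p]$, we also have $\mathrm{Mod}(S)[p]^{p^k}\le\Gamma^{p^j}$ for all large $k$. This proves Theorem B. ∎
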